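\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\CC}{\mathbb C}\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}\newcommand{\TT}{\mathbb T}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cC}{\mathcal C}\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}\newcommand{\cS}{\mathcal S}
\newcommand{\eps}{\varepsilon}

\newtheorem*{teo*}{Theorem}
\newtheorem*{cor*}{Corollary}
\newtheorem*{teoA}{Theorem A}
\newtheorem*{teoB}{Theorem B}
\newtheorem*{teoC}{Theorem C}
\newtheorem*{af}{Claim}
\newtheorem{teo}{Theorem}[section]
\newtheorem{cor}[teo]{Corollary}
\newtheorem{lema}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{quest}{Question}

\title[Partial hyperbolicity and closed transversals]{Partial hyperbolicity and closed transversals in $\TT^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider partially hyperbolic diffeomorphisms of $\TT^d$ with one-dimensional unstable bundle. When the linear part is totally irreducible, we prove that a null-homotopic closed transversal is the only obstruction to dynamical coherence with global product structure. For chain-recurrent diffeomorphisms the same holds in every isotopy class. The obstruction does occur: there are robustly incoherent partially hyperbolic diffeomorphisms of $\TT^3$ isotopic to Anosov. Finally, for $d\geq4$ irreducibility cannot be replaced by hyperbolicity, even under strong partial hyperbolicity with one-dimensional center.
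\end{abstract}

\maketitle

\section{Introduction}

\subsubsection{} Let $f$ be a diffeomorphism of $\TT^d$ with a dominated splitting $E^{cs}\oplus E^u$, where $E^u$ is one-dimensional and uniformly expanded. We call $f$ \emph{partially hyperbolic}, and \emph{dynamically coherent} if it preserves a foliation tangent to $E^{cs}$.

Potrie \cite{Pot} proved that such a diffeomorphism of $\TT^3$, if isotopic to Anosov, is dynamically coherent provided that some foliation is transverse to $E^u$. He deduced that coherence is open and closed in those isotopy classes. His theorem raises two questions: whether the transverse foliation always exists, and what happens in higher dimensions.

\subsubsection{} We answer the first question negatively, and find the exact obstruction in all dimensions. A \emph{closed transversal} of $f$ is a closed $C^1$ curve everywhere transverse to $E^{cs}$. The following summarizes the results, which are stated in Section \ref{s.results}.

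\begin{teo*}
Let $f$ be a partially hyperbolic diffeomorphism of $\TT^d$ such that all powers of its linear part are irreducible over $\QQ$. Then $f$ is dynamically coherent with global product structure if and only if it has no null-homotopic closed transversal, and this property is open and closed.

Every Anosov isotopy class of $\TT^3$ which contains a coherent partially hyperbolic diffeomorphism also contains robustly incoherent ones. For every $d\geq4$, the criterion fails in some reducible Anosov class.
\end{teo*}

On $\TT^3$ the assumption on the linear part just says that $f$ is isotopic to Anosov. Recurrence can take its place:

\begin{cor*}
A partially hyperbolic diffeomorphism of $\TT^d$ with $\Omega(f)=\TT^d$ and without null-homotopic closed transversals is dynamically coherent.
\end{cor*}

\subsubsection{} The arguments of \cite{Pot}, like those of Brin, Burago and Ivanov \cite{BI,BBI}, rest on Novikov's theorem and on the structure of Reebless foliations of $\TT^3$. In higher dimensions, Fisher, Potrie and Sambarino \cite{FPS} proved coherence in the connected component of a linear Anosov automorphism, with bundles of any dimension. Their criterion requires a transverse foliation at bounded distance from a linear one, and properness of the semiconjugacy along unstable leaves. Section 6 of \cite{HP} discusses the problem of finding a transverse foliation, and \cite{Hum} gives a recent account of what is known on tori.

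We assume no foliation, no path to a linear map and no information on the moduli of the eigenvalues. Instead we study the cone spanned by the homology classes of closed transversals, in the spirit of Schwartzman and Fried \cite{Sch,Fri}. The main step is to show that the unstable foliation has no proper trapping region. It uses an annihilator and valuation argument of the kind found in the work of Bieri and Groves \cite{BG}.

The example on $\TT^3$ uses the attractor of Franks and Williams \cite{FW}. The new observation is that, after a twist, this attractor looks from outside like an attracting circle of fixed points. Twists in a wandering region were used for a different purpose in \cite{BPP}. The examples for $d\geq4$ use the switching of bundles discovered by Rodriguez Hertz, Rodriguez Hertz and Ures \cite{HHU} and developed by Hammerlindl \cite{Ham}. We perform the switch over a derived from Anosov map, which gives a hyperbolic linear part.

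\section{Definitions and known results}

\subsection{Partial hyperbolicity and foliations}

\subsubsection{} A $C^1$ diffeomorphism $f$ of a closed manifold is \emph{partially hyperbolic} if there are a continuous invariant splitting $E^{cs}\oplus E^u$ with $\dim E^u=1$, and $n>0$, such that
$$\|Df^nv\|\geq 2\max\{1,\|Df^nw\|\}$$
for every $x$ and all unit vectors $v\in E^u(x)$, $w\in E^{cs}(x)$. It is \emph{strongly partially hyperbolic} if moreover $E^{cs}$ has a dominated splitting $E^s\oplus E^c$ with $E^s$ uniformly contracted.

These conditions are $C^1$-open, and the bundles depend continuously on $f$. The bundle $E^u$ integrates uniquely to a foliation $\cF^u$. Under forward iteration, a compact curve transverse to $E^{cs}$ grows exponentially and its tangent directions converge uniformly to $E^u$. See \cite{HPS} and \cite[Appendix B]{BDV}.

\subsubsection{} Our foliations are $C^0$, with $C^1$ leaves tangent to a continuous distribution. Following \cite{Pot}, $f$ is \emph{almost dynamically coherent} if some codimension one foliation is transverse to $E^u$. Such a foliation has \emph{global product structure} if, in the universal cover, each of its leaves meets each unstable leaf exactly once.

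On a closed $3$-manifold, a foliation transverse to $E^u$ has no Reeb components. By Novikov's theorem, no closed curve transverse to it is null-homotopic (see \cite{BI} and \cite[Section 4.3]{Pot}).

\subsubsection{} We say that $f$ is \emph{chain-recurrent} if no non-empty proper open set $U$ satisfies $f(\overline U)\subset U$. On a connected manifold this means that every point lies on periodic pseudo-orbits with arbitrarily small jumps. The property therefore passes to iterates and to lifts to finite connected covers. It holds if every point is non-wandering.

\subsection{The linear part}\label{ss.linear}

Let $\tilde f$ be a lift of $f:\TT^d\to\TT^d$, and let $A=f_*\in GL(d,\ZZ)$, so that $\tilde f-A$ is bounded. As in \cite{Pot}, $f$ is \emph{isotopic to Anosov} if $A$ is hyperbolic. We call $A$ \emph{totally irreducible} if the characteristic polynomial of $A^k$ is irreducible over $\QQ$ for all $k\geq1$. Then no power of $A$ preserves a rational subspace other than $0$ and $\RR^d$. For $d=3$, total irreducibility is equivalent to hyperbolicity.

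Let $\ell$ be a linear form with $\ell\circ A=\lambda\ell$ and $|\lambda|>1$. The limit $h_\ell=\lim_n\lambda^{-n}\ell\circ\tilde f^n$ is uniform, and gives a coordinate of Franks' semiconjugacy \cite{Fr}. For $\gamma\in\ZZ^d$ it satisfies
\begin{gather*}
h_\ell\circ\tilde f=\lambda h_\ell,\qquad h_\ell(x+\gamma)=h_\ell(x)+\ell(\gamma),\\
|h_\ell-\ell|\leq(|\lambda|-1)^{-1}\sup|\ell\circ\tilde f-\lambda\ell|.
\end{gather*}

\begin{teo}[Potrie {\cite[Theorem A]{Pot}}]\label{t.potrie}
An almost dynamically coherent partially hyperbolic diffeomorphism of $\TT^3$ isotopic to Anosov has a unique invariant foliation tangent to $E^{cs}$, and this foliation has global product structure.
\end{teo}

\section{Precise statements and organization of the paper}\label{s.results}

\subsection{Statement of results}

\subsubsection{} The first result needs only $C^1$ regularity.

\begin{teoA}
Let $f:\TT^d\to\TT^d$, $d\geq2$, be a partially hyperbolic diffeomorphism without null-homotopic closed transversals. Assume that $A=f_*$ is totally irreducible, or that $f$ is chain-recurrent. Then:
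\begin{itemize}
\item[-] There is a linear form $\ell\neq0$ with $\ell\circ A=\lambda\ell$, where $\lambda$ is real and $|\lambda|>1$ is the spectral radius of $A$.
\item[-] The level sets of $h_\ell$ are the lifted leaves of an $f$-invariant foliation $\cF^{cs}$ tangent to $E^{cs}$. It has global product structure, and the lifted unstable leaves are quasi-isometric.
\item[-] If $A$ is totally irreducible, then $\lambda$ is simple and all other eigenvalues have smaller modulus. Moreover, $\cF^{cs}$ is the only foliation, invariant or not, which is tangent to $E^{cs}$ and has global product structure.
\end{itemize}
\end{teoA}

The hypothesis on closed transversals is necessary for the conclusion, and is open and closed (Lemma \ref{l.transv}). Together with Theorem \ref{t.potrie}, that lemma gives:

\begin{cor}
In a totally irreducible isotopy class of $\TT^d$, dynamical coherence with global product structure is open and closed among partially hyperbolic diffeomorphisms. For $d=3$, the following are equivalent in such a class: dynamical coherence, almost dynamical coherence, and absence of null-homotopic closed transversals.
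\end{cor}

For $d=3$, the plane $\ker\ell$ corresponds to the two eigenvalues of smallest modulus. So Question 1 of \cite{Pot} has a positive answer.

\subsubsection{} Almost dynamical coherence cannot be removed from Theorem \ref{t.potrie}.

\begin{teoB}
Let $A\in GL(3,\ZZ)$ have a real eigenvalue whose modulus exceeds those of the other two. There is a $C^\infty$ partially hyperbolic diffeomorphism $f$ of $\TT^3$ with $f_*=A$ which has an attractor contained in a ball. Every partially hyperbolic diffeomorphism in the connected component of $f$ has a null-homotopic closed transversal. None of them is almost dynamically coherent, and so none is dynamically coherent.
\end{teoB}

By Theorem A, this covers every Anosov class of $\TT^3$ which contains a coherent partially hyperbolic diffeomorphism.

\subsubsection{} Neither can the other assumption of Theorem A be removed.

\begin{teoC}
For every $d\geq4$ there is a non-empty $C^1$-open set of strongly partially hyperbolic diffeomorphisms of $\TT^d$, isotopic to Anosov and with $\dim E^c=\dim E^u=1$, such that:
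\begin{itemize}
\item[-] $E^u$ is transverse to a linear foliation, so there are no null-homotopic closed transversals;
\item[-] no foliation is tangent to $E^s\oplus E^c$.
\end{itemize}
\end{teoC}

On $\TT^3$, every strongly partially hyperbolic diffeomorphism isotopic to Anosov is coherent \cite{Pot}. Theorem C shows that this fails in all higher dimensions. It also shows that Question 1 of \cite{FPS} has a negative answer even for one-dimensional center.

We leave two questions open.

\begin{quest}
Is there a partially hyperbolic diffeomorphism of $\TT^3$ whose linear part has non-real eigenvalues of modulus larger than $1$?
\end{quest}

\begin{quest}
For $d\geq4$ and totally irreducible $f_*$, does a foliation transverse to $E^u$ exclude null-homotopic closed transversals?
\end{quest}

\subsection{Organization of the paper}
Section \ref{s.prelim} contains two preliminary lemmas. Section \ref{s.loops} constructs the form $\ell$, and Section \ref{s.coh} completes the proof of Theorem A. Theorems B and C are proved in Sections \ref{s.B} and \ref{s.C}, which do not use Sections \ref{s.loops} and \ref{s.coh}.

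\section{Preliminary results}\label{s.prelim}

\subsection{Positive curves}

Let $f:\TT^d\to\TT^d$ be partially hyperbolic. Choose a unit vector field $X$ on $\RR^d$ spanning the lift of $E^u$, and let $\varphi_t$ be its flow. The integer translations preserving $X$ form a subgroup $\Gamma\subset\ZZ^d$ of index at most $2$. As $\tilde f$ either preserves or reverses the orientation of $E^u$ everywhere, $A\Gamma=\Gamma$. So $\tilde f$ and $\varphi_t$ descend to the torus $T=\RR^d/\Gamma$, where we give them the same names.

A non-constant piecewise $C^1$ curve is \emph{positive} if its one-sided derivatives lie in the open half-spaces $E^{cs}+\RR_{>0}X$. In $\RR^d$ or in $T$, write $x\prec y$ if a positive curve goes from $x$ to $y$. This relation is transitive, open, and invariant under $\Gamma$ and $\tilde f^{\pm2}$. Since corners can be rounded, $f$ has a null-homotopic closed transversal if and only if $x\prec x$ for some $x\in\RR^d$.

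There is $\eps>0$ such that
\begin{equation}\label{e.local}
t\geq1,\quad |x'-x|<\eps,\quad |y'-\varphi_t(x)|<\eps\quad\Longrightarrow\quad x'\prec y'.
\end{equation}
Indeed, by uniform continuity of the bundles, the curve
$$s\mapsto\varphi_s(x)+(1-s/t)(x'-x)+(s/t)(y'-\varphi_t(x)),\qquad 0\leq s\leq t,$$
is positive when $\eps$ is small.

\begin{lema}\label{l.transv}
\begin{itemize}
\item[(i)] Having a null-homotopic closed transversal is an open and closed property among partially hyperbolic diffeomorphisms.
\item[(ii)] If $f$ has one, then every foliation transverse to $E^u$ is transverse to some null-homotopic closed curve.
\item[(iii)] If a foliation $\cG$ tangent to $E^{cs}$ has global product structure, then no positive curve in $\RR^d$ has both ends in the same lifted leaf. In particular $f$ has no null-homotopic closed transversal.
\end{itemize}
\end{lema}

\begin{proof}
Fix a narrow closed cone field around $E^u$. For all $g$ near $f$, it contains $E^u_g$ in its interior and meets $E^{cs}_g$ trivially. A closed transversal of one such $g$ has a $g$-iterate tangent to the cone field, and that iterate is a closed transversal of all of them. This proves (i). A large iterate also proves (ii).

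For (iii), identify an oriented unstable leaf with $\RR$, and let $\pi:\RR^d\to\RR$ be the projection to it along $\tilde\cG$. It is continuous, because the saturation of an open transverse arc is open. It is injective on each unstable leaf, hence increasing on all of them by connectedness. A positive curve crosses the plaques of $\tilde\cG$ in the same direction as $X$. So $\pi$ increases strictly along it.
\end{proof}

\subsection{Domination from Lyapunov exponents}\label{ss.exp}

We use the following theorem of Schreiber and Sturman--Stark \cite{Schr,SS}. Let $(a_n)$ be a subadditive sequence of continuous functions over a continuous map of a compact metric space. If $\lim\frac1n\int a_n\,dm<0$ for every ergodic measure $m$, then $\max a_n<0$ for some $n$. Thus strict bounds on the exponents of all ergodic measures give uniform exponential bounds.

\begin{lema}\label{l.exp}
Let $E$ be a continuous invariant subbundle for a diffeomorphism $f$ of a closed manifold $M$. Suppose that, for each ergodic measure, all exponents of $E$ exceed all exponents of $TM/E$. Then $E$ has a continuous invariant complement, which it dominates. If also $\dim E=1$ and its exponents are positive, then $f$ is partially hyperbolic with $E^u=E$.
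\end{lema}

\begin{proof}
The quoted theorem gives $n$ such that
$$\|(Df^n|_E)^{-1}\|\,\|Df^n|_{TM/E}\|<1$$
at every point. The continuous complements of $E$ form an affine space over the sections of $\mathrm{Hom}(TM/E,E)$, and $Df^{-n}$ acts on it as a contraction. Its unique fixed point is the required complement. The last assertion follows from the same theorem.
\end{proof}

\section{The homology of positive loops}\label{s.loops}

In this section and the next, $f$ has no null-homotopic closed transversal. Our goal here is:

\begin{prop}\label{p.form}
Under the hypotheses of Theorem A, $x\prec y$ for all $x,y\in T$. The classes of positive loops of $T$ span $\RR^d$, and some real eigenform $\ell$ of $A$ is strictly positive on all of them.
\end{prop}

\subsection{A trapping region}

\begin{lema}\label{l.class}
There are an even iterate $F=\tilde f^k$, which at least doubles unstable lengths, and a non-empty open set $\cC\subset T$ with $F(\cC)=\cC$, such that:
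\begin{itemize}
\item[(i)] $x\prec y$ for all $x,y\in\cC$, and positive curves starting in $\cC$ stay in $\cC$.
\item[(ii)] The compact set $N=\overline{\varphi_1(\cC)}$ lies in $\cC$, and $F(N)\subset\varphi_1(\cC)$.
\item[(iii)] Each compact subset of $\cC$ is sent into $N$ by all large iterates of $F$.
\end{itemize}
\end{lema}

\begin{proof}
Let $\Omega\subset T$ be the non-wandering set of the flow $\varphi$. By \eqref{e.local}, each $z\in\Omega$ belongs to its \emph{class} $\{y: z\prec y\prec z\}$. Classes are open, and two of them are equal or disjoint. As $\Omega$ is compact, there are finitely many. They are permuted by $\tilde f^2$, so a large even iterate $F$ fixes each of them.

The relation $\prec$ orders the classes partially. Let $\cC$ be a maximal one. Suppose that $x\in\cC$ and $x\prec y$, and take $z$ in the $\omega$-limit set of $y$ for $\varphi$. Then $y\prec z$ by \eqref{e.local}. Maximality gives $z\in\cC$, so $y\in\cC$. This proves (i).

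Now \eqref{e.local} gives $N\subset\cC$. The sets $\varphi_t(\cC)$ decrease with $t$, and $F(\varphi_t(\cC))\subset\varphi_{2t}(\cC)$ for $t>0$. Hence $F(N)\subset\varphi_1(N)\subset\varphi_1(\cC)$. Finally, a compact subset of $\cC$ lies in $\varphi_t(\cC)$ for some $t>0$, and (iii) follows.
\end{proof}

Write $B=A^k$, and let $\tilde\cC$, $\tilde N$ be the full preimages of $\cC$, $N$ in $\RR^d$. Let $\cS\subset\Gamma$ be the set of classes of positive loops in $\cC$. Then $B\cS=\cS$ and $0\notin\cS$. Fix $z\in\tilde\cC$ and consider the semigroup
$$S=\{\gamma\in\Gamma: z\prec z+\gamma\}\subset\cS .$$
For each $\gamma\in\cS$ there is $\gamma_0$ with $\gamma_0+n\gamma\in S$ for all $n\geq0$: travel to the loop, run through it $n$ times, and return. So a linear form is non-negative on $S$ if and only if it is non-negative on $\cS$. Let $K$ be the closed convex cone of these forms.

We have $K\neq\{0\}$. Otherwise $0$ would be a convex combination of points of $S$. The coefficients could be taken rational, and clearing denominators would give $0\in S$.

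\begin{lema}\label{l.growth}
Suppose that $\cS$ spans $\RR^d$, that $\ell>0$ on $\cS$, and that $\ell\circ B=\beta\ell$. Then:
\begin{itemize}
\item[(i)] There are $c,C>0$ with $\ell(\varphi_t(x)-x)\geq ct-C$ for $x\in\tilde N$, $t\geq0$.
\item[(ii)] $\beta>1$, and $\beta$ is the spectral radius of $B$.
\item[(iii)] $h_\ell=\lim\beta^{-n}\ell\circ F^n$ increases strictly along positive curves in $\tilde\cC$.
\end{itemize}
\end{lema}

\begin{proof}
Choose $m$ orbits of $\Gamma$ in $\tilde N$ whose union is $\eps$-dense in $\tilde N$. Given $x\in\tilde N$, take points $q_0,\dots,q_n$ of these orbits with $|q_j-\varphi_j(x)|<\eps$. Then $q_j\prec q_{j+1}$ and $|q_{j+1}-q_j|\leq1+2\eps$.

If $n\geq m$, there are $i<j\leq m$ with $\gamma=q_j-q_i\in\Gamma$. This $\gamma$ lies in a fixed finite subset of $\cS$, so $\ell(\gamma)\geq c_0$ for a constant $c_0>0$. Delete the steps from $q_i$ to $q_j$, translate the rest of the chain by $-\gamma$, and repeat until fewer than $m$ steps remain. There are at least $n/m-1$ deletions, which proves (i).

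Fix $t_0$ with $ct_0-C\geq2$. By compactness and unique integrability of $E^u$, the form $\ell$ increases by at least $1$ along any curve of length $t_0$ which starts in $\tilde N$ and whose direction is close enough to $X$. Take a positive curve from $x$ to $y$ in $\tilde\cC$, and let $L_n$ be the length of its image under $F^n$. For large $n$ that image lies in $\tilde N$ and its direction is close to $X$. Therefore
\begin{equation}\label{e.growth}
\ell(F^n(y)-F^n(x))\geq L_n/t_0-C',\qquad L_n\to\infty .
\end{equation}

Apply this to a lifted loop, so that $y-x=\gamma\in\cS$. The left side is $\beta^n\ell(\gamma)$. We get $\beta>1$ and $|B^n\gamma|\leq L_n=O(\beta^n)$. Since $\cS$ spans $\RR^d$, this proves (ii). For a general positive curve, \eqref{e.growth} and the boundedness of $h_\ell-\ell$ give $\beta^n(h_\ell(y)-h_\ell(x))\to+\infty$. This proves (iii).
\end{proof}

\subsection{The chain-recurrent case}

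For a subgroup $\Gamma_0\subset\Gamma$, put
$$O(\Gamma_0)=\{x\in\RR^d: x\prec x+\gamma\text{ for some }\gamma\in\Gamma_0\}.$$

\begin{lema}\label{l.subgroup}
The set $O(\Gamma_0)$ is open. If $x$ and $y$ lie in the same component of it, then $x\prec y+\gamma$ for some $\gamma\in\Gamma_0$.
\end{lema}

\begin{proof}
If $x\prec x+\gamma$, then $x'\prec x''+\gamma$ for all $x',x''$ near $x$. Cover a path from $x$ to $y$ by finitely many such neighborhoods and use transitivity.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p.form} for chain-recurrent $f$]
By Lemma \ref{l.class}(ii), $F$ sends the closure of $\varphi_1(\cC)$ into $\varphi_1(\cC)$. So $\cC=T$.

For $\ell\in K\setminus\{0\}$, write $O_\ell=O(\Gamma\cap\ker\ell)$. We have $O_\ell\neq\RR^d$. Otherwise Lemma \ref{l.subgroup}, applied to $z$ and $z+\gamma$, would give $\ell(\gamma)\geq0$ for every $\gamma\in\Gamma$. As every point of $T$ lies on a positive loop, no non-zero form vanishes on $\cS$. So $\cS$ spans $\RR^d$ and $K$ contains no line. One of the matrices $\pm A$ preserves $\cS$. Brouwer's theorem on the space of rays of $K$ then gives an eigenform $\ell\in K\setminus\{0\}$ of $A$.

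It remains to prove that the $F$-invariant open set $O_\ell$ is empty. Suppose it is not, and define $\Gamma$-invariant open sets
$$V_t=\{x:\varphi_{[-t,t]}(x)\subset O_\ell\},\qquad t>0.$$
Since $F(V_t)\subset V_{2t}$, they are all non-empty.

Let $y$ be within $\eps$ of a point $x\in V_1$. By \eqref{e.local} and Lemma \ref{l.subgroup}, there is $\gamma\in\Gamma\cap\ker\ell$ with
$$y\prec\varphi_1(x)\prec\varphi_{-1}(x)+\gamma\prec y+\gamma .$$
Thus $\overline{V_1}\subset O_\ell$. As $\varphi_s(V_2)\subset V_1$ for $|s|\leq1$, we get $\overline{V_2}\subset V_1$. So $F(\overline{V_1})\subset V_1$. The projection of $V_1$ to $T$ is non-empty and proper, which contradicts chain-recurrence.
\end{proof}

\subsection{The totally irreducible case}

\subsubsection{} Assume now that $A$ is totally irreducible. The span of $\cS$ is a non-zero rational $B$-invariant subspace, so it is $\RR^d$. As before, $K$ contains no line and contains an eigenform $\ell\neq0$ of $B$.

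For \emph{any} such $\ell$, the span of $\Gamma\cap\ker\ell$ is a proper rational invariant subspace, and so is trivial. Hence $\ell>0$ on $\cS$, and by Lemma \ref{l.growth} its eigenvalue $\beta$ is the spectral radius of $B$. The next argument is due to Boyd \cite{Boyd}.

\begin{lema}\label{l.boyd}
The eigenvalue $\beta$ is simple, and every other eigenvalue of $B$ has smaller modulus.
\end{lema}

\begin{proof}
All powers of $B$ have simple eigenvalues. Let $\Sigma$ be the set of eigenvalues of $B$ of modulus $\beta$, and $m$ its cardinality. The product of its elements is $\pm\beta^m$. Given $\mu\in\Sigma$, choose a Galois automorphism $\sigma$ with $\sigma(\beta)=\mu$. The product of the elements of $\sigma(\Sigma)$ is $\pm\mu^m$, with the same sign. It has modulus $\beta^m$, which forces $\sigma(\Sigma)=\Sigma$. So $\mu^m=\beta^m$. As $B^m$ has simple eigenvalues, $\mu=\beta$.
\end{proof}

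Since $A$ commutes with $B$, we have $\ell\circ A=\lambda\ell$, where $\lambda$ is real, simple and strictly dominant. Let $v$ be the corresponding eigenvector with $\ell(v)=1$. No non-zero rational form vanishes on $v$, because the rational forms which do span a proper invariant subspace.

\subsubsection{} The following lemma completes the proof of Proposition \ref{p.form}.

\begin{lema}\label{l.all}
$\cC=T$.
\end{lema}

\begin{proof}
Consider $H=H_*(\tilde\cC;\CC)$ as a module over the group ring $R=\CC[\Gamma]$.

\begin{af}
$H$ is annihilated by an element $1-p$, where $p\in R$ involves only elements $\gamma$ with $\ell(\gamma)>0$.
\end{af}

Triangulate $T$ so finely that some subcomplex $P$ satisfies $N\subset P\subset\cC$. The simplicial chains of its preimage $\tilde P$ form a free $R$-module of finite rank. Fix a basis of lifted simplices.

For $t\geq1$ we have $\varphi_t(P)\subset P$. Subdivision and simplicial approximation give an $R$-linear chain map $\Phi$ which induces $(\varphi_t)_*$ on $H_*(\tilde P)$. It sends each simplex to a chain supported within the mesh of $P$ from the $\varphi_t$-image of that simplex. Take $t$ large. By Lemma \ref{l.growth}(i), the matrix entries of $\Phi$ involve only elements with $\ell(\gamma)>0$. So $\det(I-\Phi)=1-p$ with $p$ of the required form.

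By the Cayley--Hamilton theorem, $(1-p)I=(I-\Phi)Q(\Phi)$ for a polynomial $Q$ over $R$. Let $j:H_*(\tilde P)\to H$ be induced by the inclusion. The flow gives homotopies inside $\tilde\cC$ which show that $j$ is onto and that $j\circ(I-\Phi)_*=0$. The claim follows.

\begin{af}
$H$ has finite dimension over $\CC$.
\end{af}

The ring $R$ is Noetherian and $j$ is onto, so $H$ is finitely generated over $R$. It suffices to show that the zero set of its annihilator in $\mathrm{Hom}(\Gamma,\CC^*)\cong(\CC^*)^d$ is finite.

Suppose not. Then that set contains an irreducible algebraic curve. Each $\gamma\in\Gamma$ defines a non-zero rational function on the smooth projective model of the curve. Let $\nu_q(\gamma)$ be its order at a point $q$. The $\nu_q$ are integral linear forms on $\Gamma$, finitely many of which are non-zero. They are not all zero, since some coordinate is non-constant. Their sum is zero, since principal divisors have degree zero. As non-zero rational forms do not vanish on $v$, some $q$ has $\nu_q(v)>0$.

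The homeomorphism $F$ of $\tilde\cC$ satisfies $F(x+\gamma)=F(x)+B\gamma$. Hence $1-B^np$ also annihilates $H$ for every $n$, and vanishes identically on the curve. But $\beta^{-n}B^n\gamma\to\ell(\gamma)v$. So for large $n$ every monomial of $B^np$ has positive order at $q$, and $1-B^np$ takes the value $1$ there. This contradiction proves the claim.

\medskip
Let $r\geq0$ be the largest degree with $H_r(\tilde\cC;\CC)\neq0$. The abelian group $\Gamma$ has a common eigenvector in this finite-dimensional space. So there is a character $\chi$ such that $H_r(\tilde\cC;\CC)\otimes\CC_\chi$ has a non-zero invariant vector. Consider the spectral sequence of the covering,
$$E^2_{ij}=H_i\big(\Gamma;H_j(\tilde\cC;\CC)\otimes\CC_\chi\big)\ \Longrightarrow\ H_{i+j}(\cC;\CC_\chi).$$
Its terms vanish for $i>d$ and for $j>r$. Since $\Gamma\cong\ZZ^d$, the corner term $E^2_{dr}$ is the space of invariant vectors. It is non-zero and survives, so $H_{d+r}(\cC;\CC_\chi)\neq0$.

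A $d$-manifold without compact components has no homology in degrees $\geq d$, for any local coefficients. Thus the open set $\cC$ has a compact component, and $\cC=T$.
\end{proof}

\section{Dynamical coherence}\label{s.coh}

We now prove Theorem A. Take $\ell$ from Proposition \ref{p.form} and write $h=h_\ell$. Lemma \ref{l.growth} applies with $N=\cC=T$. It gives the first item of the theorem and the quasi-isometry of unstable leaves. Lemma \ref{l.boyd} gives the assertion on eigenvalues in the third item.

\subsection{Existence of the foliation}

By Lemma \ref{l.growth}(iii), $h$ increases strictly along every positive curve. Near a point $x_0$, take affine coordinates $(b,t)\in\RR^{d-1}\times\RR$ with $\partial_t=X(x_0)$. Vertical segments near $x_0$ are positive. So $(b,t)\mapsto(b,h(b,t))$ is a local homeomorphism, and the level sets of $h$ are locally graphs of continuous functions.

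If $y$ tends to $x$ within a level set, the angle between $y-x$ and $E^{cs}(x)$ tends to zero. Otherwise the segment joining them would be positive in one of its two directions. The graphs are therefore differentiable with tangent space $E^{cs}$, and so are $C^1$. We obtain a foliation of $\RR^d$ tangent to $E^{cs}$. By Subsection \ref{ss.linear}, it is invariant under $\ZZ^d$ and $\tilde f$.

By Lemma \ref{l.growth}(i), $h$ maps each unstable leaf homeomorphically onto $\RR$. Projection along unstable leaves thus retracts $\RR^d$ onto any level set. So the level sets are connected, and the foliation has global product structure.

\subsection{Uniqueness}

\begin{prop}\label{p.order}
If $A$ is totally irreducible, then $x\prec y$ in $\RR^d$ if and only if $h(x)<h(y)$.
\end{prop}

\begin{proof}
One implication is known. For the other, we first show that $K=\RR_{\geq0}\,\ell$. The cone $K$ is closed, convex, contains no line and is invariant under $B^{-1}$. By the Perron--Frobenius theorem for cones \cite{Bir}, it contains an eigenform for the spectral radius of $B^{-1}$ on the span of $K$. We saw that every eigenform of $B$ in $K$ has eigenvalue $\beta$. So all eigenvalues of $B$ on that span have modulus at least $\beta$, and the span is a line by Lemma \ref{l.boyd}.

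By duality, the closed convex cone generated by $S$ is $\{\ell\geq0\}$. Hence $v$ is interior to the cone $\mathcal E$ generated by finitely many elements $\gamma_1,\dots,\gamma_m\in S$.

Next, $S-S=\Gamma$. Indeed, every point of $T$ lies on a positive loop through the projection of $z$, so $O(S-S)=\RR^d$. Now apply Lemma \ref{l.subgroup} to $z$ and $z+\gamma$, for any $\gamma\in\Gamma$.

Let $D$ be the closed neighborhood of radius $\sum|\gamma_i|$ of a compact fundamental domain $D_0$ of $\Gamma$. There is a finite set $I\subset\Gamma$ such that each $x\in D$ satisfies $z+\alpha'\prec x\prec z+\alpha$ for some $\alpha,\alpha'\in I$. Since $S-S=\Gamma$, there is $\gamma_*$ with $\gamma_*+I-I\subset S$. Therefore
$$x\prec x'+\gamma_*+s\qquad\text{for all }x,x'\in D,\ s\in S\cup\{0\}.$$
If $x\in D_0$ and $y-x\in\gamma_*+\mathcal E$, then $y$ has the form $x'+\gamma_*+s$. By $\Gamma$-invariance, $x\prec y$ whenever $y-x\in\gamma_*+\mathcal E$.

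Finally, suppose that $h(x)<h(y)$. As $F-B$ is bounded and $\beta$ is strictly dominant,
$$\beta^{-n}\big(F^n(y)-F^n(x)\big)\longrightarrow\big(h(y)-h(x)\big)v .$$
So $F^n(x)\prec F^n(y)$ for large $n$, and then $x\prec y$.
\end{proof}

Let $\cG$ be any foliation tangent to $E^{cs}$ with global product structure. By Proposition \ref{p.order} and Lemma \ref{l.transv}(iii), each of its lifted leaves lies in a level set of $h$. Both meet every unstable leaf exactly once, so they coincide. This ends the proof of Theorem A. \qed

\section{An attractor inside a ball of $\TT^3$}\label{s.B}

\subsection{Strategy of the proof}

To prove Theorem B we first deform $A$ to a diffeomorphism with a continuous invariant line field. It satisfies the hypotheses of Lemma \ref{l.exp} except on one periodic orbit of attracting circles. We then replace a tube around each circle by a knot exterior containing a partially hyperbolic attractor. The surgery changes neither the manifold nor the linear part.

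\subsection{A substitute for an attracting circle}

Let $e^{\pm\kappa}$, with $\kappa>0$, be the eigenvalues of $B_0=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$.

\begin{prop}\label{p.plug}
There are an open $3$-manifold $V$, a compact submanifold $V_0\subset V$, a $C^\infty$ diffeomorphism $G$ of $V$ and a continuous $G$-invariant line field $Z$ such that:
\begin{itemize}
\item[(i)] $V\setminus V_0$ has coordinates $(w,\vartheta)\in\{w\in\RR^2:|w|>R\}\times\RR/\ZZ$, for some $R>0$, in which
$$G^{-1}(w,\vartheta)=(e^\kappa w,\vartheta),\qquad Z=\RR\,\partial/\partial w_2 .$$
\item[(ii)] $G(V_0)\subset\mathrm{int}\,V_0$. Every ergodic measure has exponent $\kappa$ on $Z$ and non-positive exponents on $TV/Z$.
\item[(iii)] $V_0$ is the exterior of a knot in $S^3$, and the circles $\{w=\mathrm{const}\}$ are isotopic to its meridians.
\end{itemize}
\end{prop}

\begin{proof}
\emph{The flow.} This part is the construction of \cite{FW}. Let $M_0$ be the quotient of $\TT^2\times\RR$ by $(\xi,\theta+1)\sim(B_0\xi,\theta)$. Let $Y_0$ generate the suspension flow, and let $\mathcal O$ be the orbit of the origin. Take orthonormal stable and unstable coordinates $\bar x,\bar y$ for $B_0$. The vector field $e_s=e^{\kappa\theta}\partial_{\bar x}$ and the form $\alpha=e^{\kappa\theta}d\bar y$ are defined on $M_0$.

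Near $\mathcal O$ use the coordinates $x=e^{-\kappa\theta}\bar x$, $y=e^{\kappa\theta}\bar y$ and $\theta\in\RR/\ZZ$. In them,
$$Y_0=\partial_\theta-\kappa x\partial_x+\kappa y\partial_y,\qquad e_s=\partial_x,\qquad\alpha=dy-\kappa y\,d\theta .$$
Put $\rho=\sqrt{x^2+y^2}$. Let $b(\rho)$ be a smooth non-increasing function with small support, equal to $1$ for $\rho\leq\rho_0$, and with $b'<0$ where $0<b<1$. Define
$$Y=Y_0+2\kappa\,b\,x\,e_s .$$
Let $G$ be the time-one map of $Y$ on $V=M_0\setminus\mathcal O$, and let $V_0=M_0\setminus\{\rho<\rho_0\}$.

We have $\alpha(Y)=0$ and $d\alpha=\kappa\,d\theta\wedge\alpha$, so $G^*\alpha=e^\kappa\alpha$. The plane field $\ker\alpha$ is spanned by $Y$ and $e_s$. The flow preserves the direction of $e_s$, and stretches it at the infinitesimal rate
$$\tau=\kappa\,(2b-1+2x\,\partial_xb).$$

Along orbits, $\frac{d}{dt}\rho^2=2\kappa\big((2b-1)x^2+y^2\big)$. Hence $G(V_0)\subset\mathrm{int}\,V_0$. The same formula shows that points with $b>1/2$, or with $b=1/2$ and $y\neq0$, converge to $\mathcal O$ in the past. So on the attractor $\Lambda=\bigcap_{n\geq0}G^n(V_0)$ either $b<1/2$, or $b=1/2$ and $y=0$. In both cases $\tau<0$. It follows that $\|DG^n|_{\ker\alpha}\|$ is bounded on $V_0$, uniformly in $n\geq0$.

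\medskip
\emph{The twist.} On $V\setminus V_0$ we have $Y=\partial_\theta+\kappa(x\partial_x+y\partial_y)$. Put $R=1/\rho_0$ and
$$w=\frac{(x,y)}{\rho^2},\qquad\vartheta=\theta-\frac2\kappa\log\rho\pmod 1 .$$
The map $G^{-1}$ multiplies $w$ by $e^\kappa$ and adds the integer $1$ to $\vartheta$. This is the formula in (i).

In these coordinates $y=w_2/|w|^2$ and $\theta=\vartheta-\frac2\kappa\log|w|$. Therefore
\begin{equation}\label{e.twist}
\alpha\Big(\frac{\partial}{\partial w_2}\Big)=\frac{w_1^2-w_2^2}{|w|^4}+\frac{2w_2^2}{|w|^4}=\frac1{|w|^2}>0 .
\end{equation}
The second summand comes from the twist. Without it the expression would change sign.

\medskip
\emph{The line field.} By \eqref{e.twist} and a partition of unity, there is a continuous vector field $Z_0$ on $V$ with $\alpha(Z_0)=1$ which is parallel to $\partial/\partial w_2$ outside $V_0$. Let $Z_n=e^{-\kappa n}G^n_*Z_0$. Then $\alpha(Z_n)=1$, and $Z_n=Z_0$ outside $V_0$. In particular $Z_1-Z_0$ is a section of $\ker\alpha$ supported in $V_0$. Hence
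$$\|Z_{n+1}-Z_n\|=e^{-\kappa n}\|G^n_*(Z_1-Z_0)\|\leq Ce^{-\kappa n}.$$
The uniform limit spans a continuous invariant line field $Z$ transverse to $\ker\alpha$. This completes (i). Invariant probability measures are carried by $\Lambda$, so (ii) follows from $G^*\alpha=e^\kappa\alpha$ and the bound on $\ker\alpha$.

\medskip
\emph{The topology.} The figure-eight knot is fibered with monodromy $B_0$ \cite[Chapter 5]{BZ}. So $V_0$ is its exterior, and the boundary $l$ of a fiber is the longitude. The meridian has class $t+jl$ for some integer $j$, where $t$ is the class of the circles on which $(x,y)$ is constant.

The rotation $J$ by $\pi/2$ conjugates $B_0$ to its inverse. So $(\xi,\theta)\mapsto(J\xi,-\theta)$ induces a diffeomorphism of $V_0$, which fixes $l$ and reverses $t$. Only the meridional filling of $V_0$ gives $S^3$ \cite{GL}, so this diffeomorphism preserves the meridian up to sign. Thus $j=0$, which is (iii).
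\end{proof}

\subsection{Deforming the linear map}

\subsubsection{} Let $\lambda$ be the dominant eigenvalue of $A$. Note that $|\lambda|>1$. Write $\RR^3=E\oplus\RR$, so that $A(\xi,z)=(L\xi,\lambda z)$, and give the plane $E$ a Euclidean norm with $\|L\|<|\lambda|$.

Let $\sigma$ be $-\mathrm{id}_E$ if $\det L>0$, and an orthogonal reflection otherwise. Polar decomposition gives a smooth path $L_s$ of invertible maps of norm less than $|\lambda|$, with $L_0=\sigma$ and $L_1=L$. In a small ball $\mathcal B$ around the origin, replace $A$ by
$$f_1(\xi,z)=\big(L_{\chi(|(\xi,z)|)}\,\xi,\ \lambda z\big),$$
where $\chi=0$ near $0$ and $\chi=1$ near $\partial\mathcal B$. We can make $\sup|t\chi'(t)|$ as small as we wish. Then $Df_1|_E$ is everywhere invertible, of norm less than $|\lambda|$. So $f_1$ is a local diffeomorphism homotopic to $A$, hence a diffeomorphism.

\subsubsection{} Choose a round disc $D\subset E$ with $\overline D\cap\sigma\overline D=\emptyset$, and $\delta>0$, so that $f_1(\xi,z)=(\sigma\xi,\lambda z)$ on the two cylinders $(\overline D\cup\sigma\overline D)\times[-2\delta,2\delta]$. Let $(r,\vartheta)$ be polar coordinates on $D$, with $\vartheta\in\RR/\ZZ$.

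Take an increasing diffeomorphism $p$ of the interval of radii which is the identity near both ends. We require that $p'<|\lambda|$, and that $p(r)=r_0+e^{-\kappa}(r-r_0)$ near some $r_0>0$. Let $\chi_1:\RR\to[0,1]$ be smooth, supported in $(-2\delta,2\delta)$ and equal to $1$ on $[-\delta,\delta]$. Put
$$k_1(r,\vartheta,z)=\big(r+\chi_1(z)(p(r)-r),\ \vartheta,\ z\big)$$
on the cylinder over $D$, extend it by the identity, and let $f_2=f_1\circ k_1$.

The diffeomorphism $f_2$ multiplies $dz$ by $\lambda$, and $\|Df_2|_E\|<|\lambda|$. By Lemma \ref{l.exp}, applied to $f_2^{-1}$ and $E$, it is partially hyperbolic with $E^{cs}=E$. Call $Z'$ its unstable bundle.

The set $Q=(D\cup\sigma D)\times[-\delta,\delta]$ satisfies $f_2^{-1}(Q)\subset Q$. On $Q$, the map $f_2$ is the product of a planar map with $z\mapsto\lambda z$. So the vertical direction at a point of $Q$ is the image of a vertical direction under every $Df_2^n$, $n\geq0$. Hence $Z'$ is vertical on $Q$.

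\subsubsection{} Choose an annulus around $\{r=r_0\}$ in $D$ in which $r_0$ is the only radius fixed by $p$. Let $k_2(r,\vartheta,z)=(r,\vartheta,q_r(z))$ be a diffeomorphism supported over this annulus and in $\{|z|<\delta/\lambda^2\}$, such that:
\begin{itemize}
\item[-] $\lambda^2q_r(z)=e^{-\kappa}z$ for $(r,z)$ near $(r_0,0)$;
\item[-] $z\mapsto\lambda^2q_{r_0}(z)$ has exactly two non-zero fixed points, and its derivative at both is larger than $1$.
\end{itemize}
Let $f_3=f_2\circ k_2$. It preserves $Z'$, and $f_3^{-1}(Q)\subset Q$. At the points of $Q\cap f_3^{-1}(Q)$ over $D$,
\begin{equation}\label{e.return}
f_3^2(r,\vartheta,z)=\big(p(r),\ \vartheta,\ \lambda^2q_r(z)\big).
\end{equation}
Let $c$ be the circle $\{r=r_0,\ z=0\}$.

\begin{lema}\label{l.good}
For an ergodic measure of $f_3$ not carried by $c\cup f_3(c)$, the exponent of $Z'$ is positive and exceeds those of $T\TT^3/Z'$.
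\end{lema}

\begin{proof}
If almost every orbit avoids the support of $k_2$, the exponents are those of $f_2$. Otherwise $Q$ has positive measure, and so almost every orbit stays in $Q$. The maps $p$ and $\lambda^2q_r$ in \eqref{e.return} are increasing, so a recurrent point over $D$ has $p(r)=r$ and $\lambda^2q_r(z)=z$. Its orbit meets the support of $k_2$, so $r=r_0$. If $z\neq0$, then $Df_3^2$ expands $Z'$, and has eigenvalues $e^{-\kappa}$ and $1$ on the quotient.
\end{proof}

\subsection{Proof of Theorem B}

Near $c$ put $w=(r-r_0,z)$. There $f_3^2(w,\vartheta)=(e^{-\kappa}w,\vartheta)$ and $Z'=\RR\,\partial/\partial w_2$. Extend these coordinates by iteration to the basin $W$ of $c$ for $f_3^2$. This identifies $W$ with $\RR^2\times\RR/\ZZ$, and both formulas hold on all of it. The sets $W$ and $W'=f_3(W)$ lie in the two components of $Q$. Give $W'$ the coordinates transported by $f_3$.

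Remove the solid tori $\{|w|\leq R\}$ from $W$ and $W'$. Attach in their place two copies $V,V'$ of the manifold of Proposition \ref{p.plug}, identifying the coordinates on $\{|w|>R\}$. We obtain a closed manifold $M$, the disjoint union of $V$, $V'$ and $\TT^3\setminus(W\cup W')$.

Define $f$ to be the identity from $V$ to $V'$, to be $G$ from $V'$ to $V$, and to be $f_3$ elsewhere. It agrees with $f_3$ where $|w|>e^\kappa R$, so it is a $C^\infty$ diffeomorphism. The line fields $Z$ and $Z'$ fit together to a continuous invariant line field. An ergodic measure is carried either by $V\cup V'$ or by its complement. By Proposition \ref{p.plug}(ii) and Lemmas \ref{l.good} and \ref{l.exp}, $f$ is partially hyperbolic.

We now identify $M$. The homotheties in $w$ isotope each removed solid torus, inside its cylinder, to a thin round tube whose $\vartheta$-circles are horizontal. Regard the cylinder as a ball in $S^3$. The complement of the tube in $S^3$ is a solid torus whose meridians are the $\vartheta$-circles. By Proposition \ref{p.plug}(iii), its union with $V_0$ is again $S^3$. By Alexander's theorem, the modified cylinder is still a ball.

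So there is a diffeomorphism $M\to\TT^3$ which is the identity outside the two cylinders. Under this identification $f$ equals $A$ outside the ball $\mathcal B$, and hence $f_*=A$.

The two copies of $\Lambda$ form an attractor of $f$ inside $\mathcal B$. It is a union of unstable leaves. Some unstable arc in it of length at least $1$ has endpoints as close as we wish. The curve used for \eqref{e.local} closes it up to a closed transversal in $\mathcal B$.

By Lemma \ref{l.transv}(i), every diffeomorphism in the connected component of $f$ has a null-homotopic closed transversal. By Lemma \ref{l.transv}(ii) and Novikov's theorem, none of them is almost dynamically coherent. \qed

\section{Strongly partially hyperbolic diffeomorphisms in reducible classes}\label{s.C}

\subsection{The diffeomorphism}

Let $B_1\in SL(d-2,\ZZ)$ have a simple eigenvalue $\lambda>1$, with all other eigenvalues inside the unit circle. The square of the companion matrix of the Pisot polynomial $t^{d-2}-t^{d-3}-\dots-1$ is an example. Choose an eigenvector $e$ and an eigenform $y$ for $\lambda$, with $y(e)=1$.

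Let $B_2\in SL(2,\ZZ)$ be given in eigencoordinates by $(u,s)\mapsto(\mu u,s/\mu)$, with $\mu>\lambda$. Put $A=B_2\oplus B_1$. Fix $\nu<1$ larger than the moduli of all stable eigenvalues of $A$.

Choose $u_0\in(0,1)$ and an odd increasing smooth diffeomorphism $q$ of $\RR$ such that:
\begin{itemize}
\item[-] $q'(0)=\nu$, $q(u_0)=u_0$, and $q(u)<u$ for $0<u<u_0$;
\item[-] $q'(u)\geq\mu$ for $u\geq u_0$, and $q(u)=\mu u$ for $u\geq1$.
\end{itemize}
Let $\chi:\RR\to[0,1]$ be smooth, equal to $1$ on $[-1/\mu,1/\mu]$ and to $0$ outside $(-1,1)$. For small $\delta>0$, the function
$$a(u,s)=\chi(s/\delta)\,\big(\mu u-\delta q(u/\delta)\big)$$
is supported near the origin and so is defined on $\TT^2$. Put
$$g(x)=B_2x-a(x)\partial_u,\qquad f(x,\xi)=\big(g(x),\ B_1\xi+a(x)e\big)$$
for $(x,\xi)\in\TT^2\times\TT^{d-2}$. The derivative of $g$ along $\partial_u$ is
$$g'=\mu-\partial_ua=(1-\chi)\mu+\chi\,q'(u/\delta)\geq\min q'>0 .$$
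So $g$ and $f$ are diffeomorphisms, and scaling $a$ to zero isotopes $f$ to $A$. The origin is a sink of $g$. Let $\Lambda\subset\TT^2$ be the complement of its basin.

\begin{lema}\label{l.base}
If $\delta$ is small, then $\int\log g'\,dm>\log\lambda$ for every invariant probability measure $m$ on $\Lambda$.
\end{lema}

\begin{proof}
The basin contains $\{|u|<\delta u_0,\ |s|\leq\delta/\mu\}$. So on $\Lambda$ we have $g'\geq\mu$, except in
$$\Delta=\{|u|<\delta u_0,\ \delta/\mu<|s|<\delta\}.$$
For $n\geq1$, the $n$-th iterate of a point of $\Delta$ satisfies $|s|<\delta/\mu$ and $|u|\leq\mu^n\delta$, as long as the orbit stays in a fixed chart. Hence the minimal return time to $\Delta$ tends to infinity as $\delta\to0$, and $m(\Delta)\to0$ uniformly in $m$. The lemma follows, since $\mu>\lambda$ and the lower bound on $g'$ does not depend on $\delta$.
\end{proof}

\subsection{The splitting}

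The plane field $P$ spanned by $\partial_u$ and $e$ is invariant. With $\omega=du+dy$, we have on $P$
\begin{equation}\label{e.cocycle}
f^*du=g'\,du,\qquad f^*\omega=\lambda\,\omega+(\mu-\lambda)\,du .
\end{equation}
Define
$$\sigma(x)=(\mu-\lambda)\sum_{n\geq1}\frac{\lambda^{n-1}}{g'(g^{-1}x)\cdots g'(g^{-n}x)} .$$
The complement of a small trapping neighborhood of the sink is compact and is mapped into itself by $g^{-1}$. By Lemma \ref{l.base} and Subsection \ref{ss.exp}, the series converges uniformly there. Its terms are continuous and positive, and it diverges at the sink. So $\sigma:\TT^2\to(0,\infty]$ is continuous, and is infinite only at $0$.

Let $E^u\subset P$ be the line $\{\omega=\sigma\,du\}$, which over $0$ means $\RR e$. It is continuous. It is invariant by \eqref{e.cocycle}, because $(\sigma\circ g)\,g'=\lambda\sigma+\mu-\lambda$. An ergodic measure $m$ of $f$ lies over $\Lambda$ or over $0$, and its exponents are as follows.
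$$
\begin{array}{c|ccc}
&E^u&P/E^u&T\TT^d/P\\ \hline
\text{over }\Lambda&\int\log g'\,dm>\log\lambda&\log\lambda&<\log\nu\\
\text{over }0&\log\lambda&\log\nu&<\log\nu
\end{array}
$$
Lemma \ref{l.exp} gives invariant complements $E^{cs}$ of $E^u$ and $E^s$ of $P$. With $E^c=E^{cs}\cap P$, the diffeomorphism $f$ is strongly partially hyperbolic and $\dim E^c=\dim E^u=1$.

\subsection{Proof of Theorem C}

Let $U=U_0\times\TT^{d-2}$, where $U_0$ is a small open disc around the sink with $g(\overline{U_0})\subset U_0$. The eigenforms $u$ and $y$ of $A$ give functions $h_u$ and $h_y$ for every diffeomorphism homotopic to $A$. Fix $C$ such that $|h_u-u|\leq C$ for all diffeomorphisms near $f$, with lifts near that of $f$.

\begin{lema}\label{l.robust}
Every diffeomorphism $\hat f$ which is $C^1$-close enough to $f$ has the following properties.
\begin{itemize}
\item[(i)] $\omega$ vanishes nowhere on $E^u$ or on $E^c$.
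\item[(ii)] $\|D\hat f^n|_{E^{cs}}\|<\mu^n$ everywhere, for some $n>0$.
\item[(iii)] $\hat f(\overline U)\subset U$, and $\|D\hat f^n|_{E^{cs}}\|<1$ on $\overline U$ for some $n>0$.
\item[(iv)] There is $L$ such that $u$ oscillates by more than $2C$ on the lift of each unstable arc of length $L$ centered outside $U$.
\end{itemize}
\end{lema}

\begin{proof}
These conditions are open, so we check them for $f$. Items (ii) and (iii) follow from the table and Subsection \ref{ss.exp}.

Since $\sigma>0$, the form $\omega$ does not vanish on $E^u$. Over $\Lambda$, the vector $e$ grows exponentially more slowly than $E^u$. So it spans $E^c$, and $\omega(e)=1$. Over the basin of the sink, vectors of $E^c$ are contracted in the future. By \eqref{e.cocycle}, non-zero vectors of $P\cap\ker\omega$ grow at least like $\lambda^n$. This proves (i).

An unstable leaf through a point outside $U$ projects into an unstable line of $B_2$. Along it, $du$ vanishes only over the sink, which that line meets at most once. So $u$ is unbounded on the lifted leaf. Compactness of the complement of $U$ gives (iv).
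\end{proof}

By (i), $E^u$ is transverse to the linear foliation $\ker\omega$. Lemma \ref{l.transv}(ii) then excludes null-homotopic closed transversals.

Suppose that a foliation $\cG$ is tangent to the bundle $E^{cs}$ of $\hat f$. We work in $\RR^d$, and write $\tilde U$ for the preimage of $U$. Take an open unstable arc $J\subset\tilde U$. Each forward iterate of $J$ lies in one component of $\tilde U$, where $u$ has bounded oscillation. So $h_u$ is constant on $J$. By (ii), $h_u$ is also constant on every curve tangent to $E^{cs}$. Hence $h_u$ is constant on the union $O$ of the leaves of $\tilde\cG$ through $J$, which is an open set.

Each $x\in O$ is the center of an unstable arc on which $h_u$ is constant. On all iterates of that arc, $u$ oscillates by at most $2C$. By (iv), large iterates of $x$ lie in $\tilde U$.

Leaves are complete, so Peano's theorem gives a unit speed curve $\eta:\RR\to O$ tangent to $E^c$ inside a leaf. Every compact arc of $\eta$ is eventually mapped into $\tilde U$, and then shrinks by (iii). So $h_y$ is constant on $\eta$, as is $h_u$. Therefore $u+y$ is bounded on $\eta$. But by (i) its derivative along $\eta$ is bounded away from zero. This contradiction proves Theorem C. \qed

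\end{document}
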